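\documentclass[12pt,a4paper,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemmae}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\logdet}{logdet}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\newcommand{\Hy}{\mathbb H^d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\sT}{\mathsf T}
\newcommand{\sF}{\mathsf F}
\newcommand{\sS}{\mathsf S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Twisted $L^2$-torsion of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
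\maketitle

The $L^2$-torsion of Lott \cite{Lott} and Mathai \cite{Mathai} can be twisted
with a unimodular representation $\rho$ of the fundamental group, provided the
twisted chain complex is $L^2$-acyclic and of determinant class. For a closed
hyperbolic manifold $M$ of dimension $d=2n+1$ and trivial $\rho$, Hess and
Schick \cite{HS} proved that it equals $(-1)^n\alpha_d\Vol(M)$ with
$\alpha_d>0$. We keep their normalization. Their theorem was carried over to
finite volume by L\"uck and Schick \cite{LS} and to locally symmetric spaces by
Olbrich \cite{Ol}. Bergeron and Venkatesh \cite{BV} obtained the same sign when
$\rho$ extends to the ambient Lie group. These computations rest on the
Plancherel formula, which does not apply to other representations. For a general
finite-dimensional $\rho$, $L^2$-acyclicity is due to Boschheidgen and
Jaikin-Zapirain \cite{BJ}. Whether the complex is of determinant class is asked in
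\cite[Question 0.3]{Ltwist}. It is proved there for $\rho$ factoring through a
free abelian group, and by Duan \cite{Du} in dimension three; see also \cite{BR}.

We show that the twisted torsion of $M$ is always defined, that it always has the
sign $(-1)^n$, and that per dimension of $\rho$ its absolute value is smallest
for the trivial representation. So the formula of Hess and Schick is an equality
case of a sharp inequality valid for all unimodular coefficients. These may even
lie in a finite von Neumann algebra. As a consequence, L\"uck's sign conjecture
\cite[Conjecture 11.3]{Lbook} holds for all aspherical surface bundles over $M$.
We do not determine all cases of equality, and we do not settle that conjecture
for variable negative curvature.

The proof repeatedly cuts along a totally geodesic hypersurface and doubles the
two halves. This can only lower $(-1)^n\Tor_{(2)}$, and in the limit it untwists
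the coefficients. The inequality for one step is an analogue of the volume
inequality of Agol, Storm and Thurston \cite{AST}, and iterating reflections is
the method of reflection positivity \cite{FILS}. We also use the subordination
equations of free probability \cite{Bi,Vo} and a change of lattice modelled on
\cite{LSW}.

\begin{definition}\label{def}
Let $\cA$ be a von Neumann algebra with a faithful normal finite trace $\tau$,
let $M=\Gamma\backslash\Hy$ be a closed hyperbolic manifold, and let
$\rho\colon\Gamma\to GL(\cA)$ be a homomorphism. We put $\dim\rho=\tau(1)$ and
call $\rho$ \emph{unimodular} if $\tau(\log|\rho(\gamma)|)=0$ for all $\gamma$.
The main example is $\rho\colon\Gamma\to SL_k(\mathbb C)$, with
$\cA=M_k(\mathbb C)$ and $\dim\rho=k$.

A \emph{metric} is a continuous map $h$ from $\Hy$ to the positive invertible
elements of $\cA$ with $\rho(\gamma)^*h(\gamma x)\rho(\gamma)=h(x)$. Metrics
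exist by a partition of unity. We call $E=(\rho,h)$ a \emph{bundle}. Fix a
$\Gamma$-invariant cell decomposition $K$ of $\Hy$ into compact convex
polytopes, and let $b_e$ be the circumcentre of the cell $e$. Let $C_j(E)$ be the
Hilbert space of $j$-chains $\sum\xi_e e$, $\xi_e\in L^2(\cA)$, with squared norm
$\sum\|h(b_e)^{1/2}\xi_e\|_2^2$ and the usual boundary maps $\partial_j$. The
diagonal action of $\Gamma$ and the right action of $\cA$ make $C_*(E)$ a complex
of finitely generated Hilbert modules. An endomorphism $P$ has the trace
$\sum_{e\in\Gamma\backslash K}\tau(P(e,e))$.

A Hilbert complex is \emph{det-acyclic} if it is $L^2$-acyclic and of determinant
class. Its torsion is then
$$\Tor C_*=2\sum_j(-1)^{j+1}\logdet\partial_j ,$$
where $\det$ is the Fuglede--Kadison determinant on the complement of the kernel.
If $\rho$ is unimodular, $h$ can be rescaled so that $\tau(\log h)=0$, and with
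such a metric we put $\Tor_{(2)}(M;\rho)=\Tor C_*(E)$. For any other metric
\begin{equation}\label{anomaly}
\Tor C_*(E)=\Tor_{(2)}(M;\rho)+\sum_{e\in\Gamma\backslash K}(-1)^{\dim e}\tau(\log h(b_e)).
\end{equation}
For finite-dimensional $\rho$ this is twice the invariant of \cite{Ltwist}. For
trivial $\rho$ it is the analytic torsion of \cite{HS}, by \cite{BFKM}.
\end{definition}

\begin{theorem}\label{main}
Let $M$ be a closed hyperbolic manifold of dimension $d=2n+1\ge3$ and let $\rho$
be any unimodular representation of $\pi_1(M)$. Then the twisted complex is
det-acyclic and
$$(-1)^n\Tor_{(2)}(M;\rho)\ \ge\ \dim\rho\cdot\alpha_d\Vol(M)\ >\ 0 .$$
Here $\alpha_3=\frac1{3\pi}$, $\alpha_5=\frac{62}{45\pi^2}$,
$\alpha_7=\frac{221}{35\pi^3},\dots$ are the constants of \cite{HS}. Equality
holds whenever $\rho$ is unitary.
\end{theorem}

The last assertion is clear: for unitary $\rho$ take $h=1$, and the spectral
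measures are $\dim\rho$ times the untwisted ones. Besides \cite{HS} we use three
known facts.

\begin{itemize}
\item \emph{Sum formula.} If two terms of a short exact sequence of Hilbert
complexes are det-acyclic, so is the third. The torsion is additive if the
sequence splits orthogonally in each degree \cite[Theorem 3.35]{Lbook}. This
holds over any finite von Neumann algebra, see \cite{BFK}.
\item The untwisted $L^2$-Betti numbers of a closed hyperbolic $d$-manifold vanish
in degrees $j\ne d/2$, and its Novikov--Shubin invariants are at least $1$
\cite[Theorems 2.68 and 5.12]{Lbook}.
\item For every $d\ge2$ there is a compact hyperbolic $d$-manifold with connected
nonempty totally geodesic boundary. This is classical for $d\le3$ and due to Long
and Reid \cite{LR} in general.
\end{itemize}

We begin with the algebraic form of the reflection inequality. Identity
\eqref{bethe} in its proof is a version of the Bethe formula for determinants on
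trees, compare \cite{BBGSS}. For a positive operator $a$ we write
$\ell(a)=\tr\log a\in[-\infty,\infty)$.

\begin{lemmae}\label{reflect}
Let $\cM_+,\cM_-$ be von Neumann subalgebras of a finite von Neumann algebra
which are free over a common subalgebra $\cB$ with respect to the trace
preserving expectation $\mathbb E$. Let $\iota$ be a trace preserving involutive
automorphism which fixes $\cB$ pointwise and exchanges $\cM_+$ and $\cM_-$. Then
for positive $a\in\cM_+$ and $b\in\cM_-$
$$2\ell(a+b)\ge\ell(a+\iota a)+\ell(b+\iota b).$$
\end{lemmae}

\begin{proof}
By monotone convergence we may assume $c^{-1}\le a,b\le c$. For $0\le x\in\cB$ put
$$\Phi_a(x)=\bigl(\mathbb E(a+x)^{-1}\bigr)^{-1}-x .$$
Then $c^{-1}\le\Phi_a(x)\le c$. With respect to $L^2(\cB)\oplus L^2(\cB)^\perp$
the operator $x$ is block diagonal, and Schur's formula gives
$\Phi_a(x)=a_{00}-a_{01}(a_{11}+x_{11})^{-1}a_{10}$. So $\Phi_a$ is increasing
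and strongly continuous on bounded sets. Iterating $\Phi_b\Phi_a$ from $0$, we
obtain positive invertible $x,y\in\cB$ with
$$\mathbb E(a+x)^{-1}=(x+y)^{-1}=\mathbb E(b+y)^{-1}.$$
We claim that these equations imply
\begin{equation}\label{bethe}
\ell(a+b)=\ell(a+x)+\ell(b+y)-\ell(x+y).
\end{equation}
Multiplying everything on both sides by $(x+y)^{-1/2}$, we may assume $x+y=1$.
Then $u=(a+x)^{-1}-1$ and $v=(b+y)^{-1}-1$ have expectation $0$. For $0\le t\le1$
we have $0<1+tu\le x^{-1}$, so $a_t=(1+tu)^{-1}-x$ is positive. Hence
$$1-tuv=(a_t+x)^{-1}(a_t+b)(b+y)^{-1}$$
is invertible, and $\logdet(1-tuv)$ is real analytic on $[0,1]$. It vanishes for
small $t$, because $\tr(uv)^m=0$ for $m\ge1$ by freeness. Taking $t=1$ gives
\eqref{bethe}.

Put $g_a(z)=2\ell(a+z)-\ell(2z)$ and $z=(x+y)/2$. Since $\ell$ is concave,
$$\ell(a+z)\le\ell(a+x)+\tr\bigl((x+y)^{-1}(z-x)\bigr),$$
and likewise for $b$ and $y$. The two linear terms cancel, so \eqref{bethe} gives
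$2\ell(a+b)\ge g_a(z)+g_b(z)$.

It remains to see that $g_a(z)\ge\ell(a+\iota a)$. Iterating
$\Phi_a=\Phi_{\iota a}$ from $0$ gives $w$ with
$\mathbb E(a+w)^{-1}=(2w)^{-1}$, and $\ell(a+\iota a)=g_a(w)$ by \eqref{bethe}.
As before we may assume $w=1$. Write $z=e^s$. The function
$t\mapsto g_a(e^{ts})$ has derivative $0$ at $t=0$. Its second derivative is
$2\tr(ps(1-p)s)\ge0$, where $p=e^{ts/2}(a+e^{ts})^{-1}e^{ts/2}$ lies between $0$
and $1$. So $g_a(z)\ge g_a(w)$.
\end{proof}

Until the end of Corollary \ref{detclass}, $d\ge2$ is arbitrary and $\rho$ need
not be unimodular. We normalize $\tau(1)=1$, and we divide the traces on chain
complexes, hence also dimensions and $\logdet$, by the volume of the underlying
manifold.

Fix the double $X=X_+\cup_\Sigma X_-=\Lambda\backslash\Hy$ of a compact hyperbolic
manifold with connected totally geodesic boundary $\Sigma$. Let $\iota$ be the
reflection in $\Sigma$. Choose a $\Lambda$-invariant decomposition $L$ of $\Hy$
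into compact convex polytopes such that $\iota$ permutes the cells of $X$ and
$\Sigma$ is a subcomplex. Let $R\ge2$ exceed the diameters of all cells of $K$
and $L$. We write $|xy|$ for the distance in $\Hy$.

For positive invertible $p,q\in\cA$ put
$$\delta(p,q)=\tau(p^{-1}q+q^{-1}p-2)=\|p^{-1/2}(p-q)q^{-1/2}\|_2^2 .$$
Then
\begin{equation}\label{delta}
\|p^{1/2}q^{-1/2}-1\|_2^2\le\delta(p,q),\qquad
|\tau(\log p)-\tau(\log q)|^2\le\delta(p,q).
\end{equation}
Indeed, put $\lambda=\tau(\log p)-\tau(\log q)$. From $t\ge1+\log t$ we get
$\tau(p^{1/2}q^{-1/2})\ge1+\lambda/2$ and $\tau(p^{-1}q)\ge1-\lambda$, which give
the first inequality. The second follows from $\log^2t\le t+t^{-1}-2$.

Fix $\kappa>0$. A bundle has \emph{type} $(B,\eps)$, where $B\ge2$ and
$0<\eps\le2Be^{\kappa R}$, if
$$h(y)\le Be^{\kappa|xy|}h(x)\ \text{ for all }x,y,\qquad
\delta(h(x),h(y))\le\eps\ \text{ for }|xy|\le R .$$
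By compactness of $M$, a given bundle has some type if $\kappa$ is large. The
letter $W$ will stand for bounds of the form $cB^c$, where $c$ may change from
line to line but depends only on $M,X,K,L,R,\kappa$.

\begin{definition}
We use three operations on bundles.

\emph{Transfer from $M$ to $X$.} Let $G$ be the isometry group of $\Hy$ and
$\Omega\subset G$ a relatively compact fundamental domain for
$\Gamma\backslash G$, with normalized Haar measure. For $g\in\Omega$ and
$\lambda\in\Lambda$ write $g\lambda=\gamma(g,\lambda)(g\cdot\lambda)$ with
$\gamma(g,\lambda)\in\Gamma$ and $g\cdot\lambda\in\Omega$. Let $U_\lambda$ be the
unitaries in $L^\infty(\Omega)\rtimes\Lambda$ which implement this action. The
bundle $\sT E$ on $X$ has the algebra
$\cA\bar\otimes(L^\infty(\Omega)\rtimes\Lambda)$, the representation
$\sT\rho(\lambda)=\rho(\gamma(\cdot,\lambda))U_\lambda$, and the metric
$x\mapsto(g\mapsto h(gx))$. The case $M=X$, $K=L$ is allowed.

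\emph{Folding.} Let $f_\pm\colon X\to X$ be the identity on $X_\pm$ and $\iota$
on $X_\mp$. Let $\tilde f_\pm\colon\Hy\to\Hy$ be the lifts which fix a chosen lift
of $\Sigma$. For a bundle $E$ on $X$ put $\sF E=f_+^*E\oplus f_-^*E$, with the
algebra $\cA\oplus\cA$, the trace $\frac12(\tau\oplus\tau)$ and the metric
$h\tilde f_+\oplus h\tilde f_-$. Its representation is denoted by $\sF\rho$.

\emph{Smoothing.} The bundle $\sS E$ has the same representation as $E$ and the
metric $h^\sharp(x)=\int\phi(|xz|)h(z)\,dz$. Here $\phi(|xz|)$ is a fixed smooth
probability density supported in $|xz|\le1$.
\end{definition}

Transfer and folding preserve the type, since the maps $\tilde f_\pm$ are
$1$-Lipschitz. They also preserve the condition $\tau(\log h)=0$, and hence
unimodularity.

\begin{lemmae}\label{transfer}
Let $E$ have type $(B,\eps)$. The complexes $C_*(E)$ and $C_*(\sT E)$ have the
same spectral measures as two complexes $C_*(K)$ and $C_*(L)$, both of which are
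chain homotopy equivalent to a third complex $C_*(J)$ by maps and homotopies of
norm at most $W$. If $\rho$ is unimodular and $C_*(E)$ is det-acyclic, then so is
$C_*(\sT E)$, and
$$\frac{\Tor_{(2)}(M;\rho)}{\Vol(M)}=\frac{\Tor_{(2)}(X;\sT\rho)}{\Vol(X)} .$$
\end{lemmae}

\begin{proof}
For $g\Lambda\in G/\Lambda$ consider three decompositions of $\Hy$: $K$, $gL$, and
the decomposition $J_g$ whose open cells are the nonempty intersections of open
cells of $K$ and $gL$. They are locally finite, uniformly in $g$. Form their chain
complexes with the metric $h$ and integrate over the probability space
$G/\Lambda$. This gives Hilbert complexes $C_*(K)$, $C_*(L)$, $C_*(J)$ with
commuting actions of $\cA$ and $L^\infty(G/\Lambda)\rtimes\Gamma$. The trace is the
mean over $G/\Lambda$ of the sum of the $\tau(P(e,e))$ over the cells with $b_e$
in a fundamental domain $M_0$ of $\Gamma$, divided by $\Vol(M)$.

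Clearly $C_*(K)$ has the spectral measures of $C_*(E)$. Let $P$ be a function of
$\partial_j\partial_j^*$ on $C_{j-1}(L)$ and put $t(g,e)=\tau(P_g(ge,ge))$ for
$e\in L$. Normalize Haar measure so that it projects to the Riemannian volume.
Since $G$ is unimodular, unfolding the integral gives
$$\int_{G/\Lambda}\sum_{e\in L}1_{M_0}(gb_e)\,t(g,e)\,dg
=\sum_{e\in\Lambda\backslash L}\int_{\Gamma\backslash G}t(g,e)\,dg .$$
After division by $\Vol(M)\Vol(X)$ the left side is $\tr P$ and the right side is
the corresponding trace for $\sT E$.

Consider the cone of either subdivision map $C_*(K)\to C_*(J)$ or
$C_*(L)\to C_*(J)$. Filter it by the dimension of the coarse cell which carries a
given cell. The quotients are sums, over the coarse cells $e$, of complexes
$Z_e\otimes L^2(\cA)$. Here $Z_e$ is the cone of the subdivision map
$\mathbb Ze\to C_*(\bar e,\partial e)$. The $Z_e$ are acyclic based
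$\mathbb Z$-complexes, and there are only finitely many up to isomorphism. Choose
contractions of them, measurably and equivariantly. We obtain a map $s$ of norm at
most $W$ with $\partial s+s\partial=1-\nu$, where $\nu$ lowers the filtration. So
$s(1-\nu)^{-1}$ is a contraction of the cone of norm at most $W$. Its components
are the required inverse and homotopies.

Now let $\tau(\log h)=0$. On $Z_e\otimes L^2(\cA)$ we may replace all values of
$h$ by $h(b_e)$ without changing the torsion. The torsion is then that of $Z_e$,
which is $0$. By the sum formula both cones have torsion $0$, and the last claim
follows.
\end{proof}

\begin{lemmae}\label{untwist}
Let $E$ be a bundle on $M$ and $Q\ge2$ an integer. Put $E_1=\sT E$ and
$$E_{k+1}=\begin{cases}\sT\sF\sS E_k&\text{if }k\in\{1,Q,Q^2,\dots\},\\
\sT\sF E_k&\text{otherwise.}\end{cases}$$
If $Q$ is large, then $E_k$ has a type $(B_k,\eps_k)$ such that $B_k$ grows at
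most polynomially and $\eps_k$ decays faster than every power of $k$.
\end{lemmae}

\begin{proof}
First let $E$ be a bundle of type $(B,\eps)$ on $X$. Averaging the growth
condition shows that $h^\sharp$ satisfies it with $e^{2\kappa}B$ in place of $B$,
and that $W^{-1}h\le h^\sharp\le Wh$. We claim that
\begin{equation}\label{lip}
\delta(h^\sharp(x),h^\sharp(y))\le W\eps\,|xy|\qquad\text{for }|xy|\le R.
\end{equation}
Let $o$ be the midpoint of $x,y$ and $\|v\|_o=\|h(o)^{-1/2}vh(o)^{-1/2}\|_2$. If
$p,q$ lie between $W^{-1}h(o)$ and $Wh(o)$, then $\delta(p,q)$ and $\|p-q\|_o^2$
agree up to a factor $W$. In
$$h^\sharp(x)-h^\sharp(y)=\int\bigl(\phi(|xz|)-\phi(|yz|)\bigr)\bigl(h(z)-h(o)\bigr)\,dz$$
only points with $|oz|\le R$ occur. So the left side has norm at most
$W\eps^{1/2}|xy|$, which gives \eqref{lip}.

Next let $|xy|=r\le R$. Choose a random sign and a random
$g\in\Lambda\backslash G$, and put $r'=|\tilde f_\pm(gx)\,\tilde f_\pm(gy)|$. Then
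$r'\le r$, and the law of $r'$ depends only on $r$. This defines a Markov chain on
$[0,R]$. If $\delta(h(x),h(y))\le\omega(|xy|)$ for $|xy|\le R$, then the metric of
$\sT\sF E$ satisfies the same bound with $\omega(r)$ replaced by the mean of
$\omega(r')$.

Fix a small $\theta>0$. Since $\Sigma$ has a collar, the following event has
probability at least $c_0r$, for some $c_0>0$: the midpoint of the segment
$[gx,gy]$ is within $\theta r$ of a lift of $\Sigma$, and its direction is within
the angle $\theta$ of the normal. If $\sigma$ is the reflection in this lift and
$\theta$ is small enough, then $|gx\,\sigma gy|\le r/2$. Now
$\tilde f_\pm\sigma=\tilde f_\pm$, because both sides lift the same map and agree
on the mirror of $\sigma$. Hence $r'\le r/2$ on this event, and the mean of $r'$
is at most $r-c_0r^2/2$. By Jensen's inequality the means $\bar r_m$ after $m$
steps satisfy $\bar r_{m+1}\le\bar r_m-c_0\bar r_m^2/2$. Therefore
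$\bar r_m\le2/(c_0m)$.

Together with \eqref{lip} this shows that for $Q^i<k\le Q^{i+1}$ we can take
$$B_k=B_1e^{2\kappa(i+1)},\qquad \eps_k\le\frac{c_1^{\,i+1}}{k-Q^i}\,\eps_{Q^i},$$
where $c_1\ge1$ does not depend on $Q$ or $i$. For $Q\ge2c_1$ we get
$\eps_{Q^{i+1}}\le c_12^{-i}\eps_{Q^i}$, and the assertion follows.
\end{proof}

The Fuglede--Kadison determinant is only upper semicontinuous, so Lemma
\ref{untwist} alone does not give the lower bounds we need. We must control the
spectrum near $0$. For $C_*(E)$, or any complex of Lemma \ref{transfer}, and a
degree $j$, put $\triangle=\partial_j\partial_j^*$ and
$$N_j(t)=\tr 1_{(t^2,\infty)}(\triangle),\qquad
\Theta(\mu)=\int_\mu^\infty\bigl(N^0_j(t)-N_j(t)\bigr)\frac{dt}t\quad(\mu>0).$$
The superscript $0$ refers to the same cell decomposition with trivial
coefficients and $h=1$. By the bound on the Novikov--Shubin invariants and their
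homotopy invariance,
\begin{equation}\label{NS}
0\le N_j^0(0)-N_j^0(t)\le ct^{1/2}.
\end{equation}

\begin{lemmae}\label{compare}
For a bundle of type $(B,\eps)$ and a Lipschitz function $\varphi$ we have
\begin{gather}
|\tr\varphi(\triangle)-\tr\varphi(\triangle^0)|\le W\eps^{1/4}\operatorname{Lip}(\varphi),
\qquad|\Theta(\mu)|\le W\eps^{1/4}\mu^{-2},\label{test}\\
|N_j(t)-N_j^0(0)|\le W(\eps^{1/24}+t^{1/2})\qquad(t\ge0).\label{count}
\end{gather}
\end{lemmae}

\begin{proof}
Conjugate by $h^{1/2}$, so that the norm on chains is the standard one. The
entries of $\partial_j$ become $[e:e']\,h(b_{e'})^{1/2}h(b_e)^{-1/2}$. So
$\|\triangle\|\le W$. By \eqref{delta} the entries of $\triangle-\triangle^0$ have
$L^2$-norm at most $W\eps^{1/2}$, and the number of nonzero entries in each row
and column is bounded. Hence
$\|(\triangle-\triangle^0)(\xi\otimes1)\|\le W\eps^{1/2}$ for every scalar unit
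chain $\xi$. The operator $e^{it\triangle^0}$ preserves such chains, so Duhamel's
formula gives
$$|\tr e^{is\triangle}-\tr e^{is\triangle^0}|\le W\eps^{1/2}|s| .$$

Let $\operatorname{Lip}(\varphi)=1$. After subtracting a constant and changing
$\varphi$ off the spectra, we may assume that it is supported in an interval of
length $W$. Mollifying at scale $\theta$ changes $\varphi$ by at most $\theta$ and
gives a function $\varphi_\theta$ with
$\int|s\,\hat\varphi_\theta(s)|\,ds\le W/\theta$. The choice $\theta=\eps^{1/4}$
proves the first part of \eqref{test}. The second part is the case
$\varphi(x)=\frac12\log^+(x/\mu^2)$.

Put $s=t+\eps^{1/12}$ and let $\varphi$ rise linearly from $0$ at $s^2$ to $1$ at
$4s^2$. Then \eqref{test} and \eqref{NS} give
$$N_j(t)\ge N_j^0(2s)-W\eps^{1/12}\ge N_j^0(0)-W(\eps^{1/24}+t^{1/2}).$$
For the upper bound choose $i\in\{j-1,j\}$ different from $d/2$. Then
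\begin{equation}\label{rank}
N_i(0)+N_{i+1}(0)\le\dim C_i=N_i^0(0)+N_{i+1}^0(0).
\end{equation}
The lower bound for the other summand on the left thus gives the upper bound for
$N_j(0)$, and $N_j(t)\le N_j(0)$.
\end{proof}

The point of the next lemma is that the errors do not depend on $\mu$.

\begin{lemmae}\label{steps}
Let $E$ have type $(B,\eps)$. Then for all $j$ and all $\mu>0$
$$\Theta_E(\mu)\le\Theta_{E'}(\mu)+W\eps^{1/48},\qquad E'\in\{\sT E,\ \sS E,\ \sF E\}.$$
\end{lemmae}

\begin{proof}
\emph{Transfer and smoothing.} By Lemma \ref{transfer} and
$W^{-1}h\le h^\sharp\le Wh$, it suffices to compare two complexes $C_*,C'_*$ which
satisfy Lemma \ref{compare} and are homotopy equivalent by maps $u,v$ and
homotopies of norm at most $W_0=cB^c$. Their untwisted versions are homotopy
equivalent as well. Put $W_1=2W_0^2$ and $D(t)=N_j^0(0)-N_j(t)$. We claim that
\begin{equation}\label{dilate}
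D(t)\le D'(W_1t)\qquad\text{for }t\le1/W_1 .
\end{equation}
This is the argument of Gromov and Shubin \cite{GS}. Work modulo the closures of
the boundaries. If $\|\partial x\|\le t\|x\|$, the homotopy between $vu$ and $1$
gives $\|x\|\le W_0\|ux\|+W_0t\|x\|$. So $\|x\|\le2W_0\|ux\|$ and
$\|\partial ux\|\le W_1t\|ux\|$. Comparing dimensions and cancelling the $j$-th
Betti numbers, we get $N_j(0)-N_j(t)\le N_j'(0)-N_j'(W_1t)$. Moreover $D(0)$ is an
alternating sum of differences of twisted and untwisted Betti numbers, so
$D(0)=D'(0)$. This proves \eqref{dilate}.

Let $\nu=\min(\eps^{1/12},1/W_1)$. For $\mu\ge\nu$, both $|\Theta(\mu)|$ and
$|\Theta'(\mu)|$ are at most $W\eps^{1/12}$ by \eqref{test}. For $\mu<\nu$ we have
by \eqref{NS}
\begin{equation}\label{split}
\Theta(\mu)=\Theta(\nu)+\int_\mu^\nu D(t)\frac{dt}t+O(\nu^{1/2}),
\end{equation}
and likewise for $\Theta'$. By \eqref{dilate}
$$\int_\mu^\nu D\,\frac{dt}t\le\int_{W_1\mu}^{W_1\nu}D'\,\frac{dt}t
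\le\int_\mu^\nu D'\,\frac{dt}t+2\log W_1\sup_{t\le W_1\nu}|D'(t)| .$$
The last term is at most $W\eps^{1/24}$ by \eqref{count}.

\emph{Folding.} We have $\Lambda=\Lambda_+*_{\Lambda_\Sigma}\Lambda_-$, where the
three groups are the fundamental groups of $X_\pm$ and $\Sigma$. Choose
representatives of the cells in the chosen lift of $\Sigma$ and, symmetrically, in
the two adjacent lifts of $X_\pm$. Operators on the chains over $X_\pm$ become
matrices over $\cA\bar\otimes\mathcal N\Lambda_\pm$, where $\mathcal N$ denotes
the group von Neumann algebra. These two algebras are free over
$\cA\bar\otimes\mathcal N\Lambda_\Sigma$, and $\iota$ exchanges them.

Write $\triangle+\mu^2$ as the sum of the positive operators
$\partial1_e\partial^*$, for the $j$-cells $e$ of $X$, and $\mu^21_{e'}$, for the
$(j-1)$-cells $e'$. Let $P_\pm$ collect the terms belonging to $X_\pm$, those in
$\Sigma$ with weight $\frac12$. Then $P_\pm$ is positive and invertible on the
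chains over $X_\pm$. Let $P_\pm^\circ$ be its block on the cells outside $\Sigma$,
and $a_\pm$ its Schur complement on the cells in $\Sigma$. Then
$$\ell(\triangle+\mu^2)=\ell(P_+^\circ)+\ell(P_-^\circ)+\ell(a_++a_-).$$
For $f_\pm^*E$ the corresponding number is
$2\ell(P^\circ_\pm)+\ell(a_\pm+\iota a_\pm)$. So Lemma \ref{reflect} gives
\begin{equation}\label{mass}
\ell(\triangle_E+\mu^2)\ge\ell(\triangle_{\sF E}+\mu^2).
\end{equation}

Now $\log(1+x)=\log^+x+\psi(x)$ with $\psi(x)=\log(1+\min(x,1/x))$. Thus
\eqref{mass} implies
$$2\Theta_E(\mu)-2\Theta_{\sF E}(\mu)\le
\tr\psi(\triangle_E/\mu^2)-\tr\psi(\triangle_{\sF E}/\mu^2).$$
For $\mu\ge\eps^{1/12}$ the right side is at most $W\eps^{1/12}$ by \eqref{test}.
For smaller $\mu$ it is at most
$$\tr\psi(\triangle_E/\mu^2)\le N_j(0)-N_j(\mu^{1/2})+c\mu\le W\eps^{1/48},$$
by \eqref{count}.
\end{proof}

\begin{corollary}\label{detclass}
For every bundle $E$ on a closed hyperbolic manifold of dimension $d\ge2$, the
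complex $C_*(E)$ is of determinant class and has the same $L^2$-Betti numbers as
the untwisted complex. For the bundles $E_k$ of Lemma \ref{untwist} and every $j$,
$$\lim_{k\to\infty}\logdet\partial_j(E_k)=\logdet\partial_j^0 .$$
\end{corollary}

\begin{proof}
Write $\Theta_k$ for $\Theta_{E_k}$. By \eqref{lip}, smoothing changes the type by
factors $W$ at most. So Lemma \ref{steps} gives
$$\Theta_k(\mu)\le\Theta_{k+1}(\mu)+cB_k^c\eps_k^{1/48},$$
and these errors are summable by Lemma \ref{untwist}. For fixed $\mu$ we have
$\Theta_k(\mu)\to0$ by \eqref{test}. Hence
\begin{equation}\label{tail}
\sup_{\mu>0}\Theta_k(\mu)\le\sum_{i\ge k}cB_i^c\eps_i^{1/48}\longrightarrow0
\qquad(k\to\infty).
\end{equation}
By Lemma \ref{steps}, $\Theta_E$ is also bounded above.

As $\mu\to0$ we have $\Theta_E(\mu)=(N_j^0(0)-N_j(0)+o(1))\log(1/\mu)$. So
$N_j(0)\ge N_j^0(0)$ for all $j$, and \eqref{rank} forces equality. This is the
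claim about Betti numbers. Now $D(t)=N_j(0)-N_j(t)\ge0$, and by \eqref{split} the
upper bound on $\Theta_E$ says that $\int_0^1D(t)\,dt/t$ is finite. This is
determinant class, and
$$\Theta_E(0)=\logdet\partial_j^0-\logdet\partial_j(E).$$

The same applies to each $E_k$. By \eqref{tail}, $\limsup\Theta_k(0)\le0$. By
\eqref{split} and $D\ge0$ we have $\Theta_k(0)\ge\Theta_k(\nu)-c\nu^{1/2}$ for
every $\nu>0$. Letting first $k\to\infty$ and then $\nu\to0$ gives
$\liminf\Theta_k(0)\ge0$.
\end{proof}

Inequality \eqref{mass} holds in every degree, so it gives no information about
an alternating sum. For the torsion we apply Lemma \ref{reflect} once more, this
time on the $L^2$-homology of $\Sigma$.

\begin{lemmae}\label{monotone}
Let $d=2n+1\ge3$ and let $\rho$ be a unimodular representation of $\pi_1(X)$. Then
$$(-1)^n\Tor_{(2)}(X;\rho)\ge(-1)^n\Tor_{(2)}(X;\sF\rho).$$
\end{lemmae}

\begin{proof}
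Choose $h$ with $\tau(\log h)=0$. The chains over $\Sigma$ and $X_\pm$ form
subcomplexes $C^\Sigma$ and $C^\pm$ of $C_*(E)$, and there is an exact sequence
$$0\to C^\Sigma\xrightarrow{\ i\ }C^+\oplus C^-\to C_*(E)\to0 .$$
Split $C^\Sigma=\cH^\Sigma\oplus A^\Sigma$ and $C^\pm=\cH^\pm\oplus A^\pm$
orthogonally into the harmonic chains and an $L^2$-acyclic complex. By Corollary
\ref{detclass}, $C_*(E)$ is det-acyclic. By the same corollary for the
$2n$-manifold $\Sigma$, the complex $A^\Sigma$ is det-acyclic and $\cH^\Sigma$ is
concentrated in degree $n$.

We check that $A^\pm$ are of determinant class. The complex
$\bar C=(C^+\oplus C^-)/i\cH^\Sigma$ is an extension of $C_*(E)$ by $A^\Sigma$,
hence det-acyclic. Passing from $C^+\oplus C^-$ to $\bar C$ does not change the
nonzero spectrum of $\partial_j$ for $j\ne n+1$. The map $\partial_{n+1}$ is
composed with an orthogonal projection, and it keeps its kernel because $\bar C$
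is $L^2$-acyclic. So its determinant does not increase, and $C^+\oplus C^-$ is of
determinant class.

The cone of $i$ is det-acyclic, and its torsion differs from that of $C_*(E)$ by
a constant $c'$ which depends only on the cell structure. It contains the
subcomplex $A^+\oplus A^-$. The quotient contains the cone of the induced map
$$S=(S_+,S_-)\colon\cH^\Sigma\to\cH^+\oplus\cH^-,$$
and the remaining quotient is the suspension of $A^\Sigma$. By the sum formula
$\cone(S)$ is det-acyclic, so $S$ is injective, and
$$\Tor C_*(E)=c'+\Tor A^++\Tor A^--\Tor A^\Sigma+(-1)^n\ell(a_++a_-),$$
where $a_\pm=S_\pm^*S_\pm$. The same argument for $f_\pm^*E$ gives
$$\Tor C_*(f_\pm^*E)=c'+2\Tor A^\pm-\Tor A^\Sigma+(-1)^n\ell(a_\pm+\iota a_\pm).$$
The projection $p$ onto $\cH^\Sigma$ is a matrix over
$\cA\bar\otimes\mathcal N\Lambda_\Sigma$, and $a_\pm$ is a matrix over
$\cA\bar\otimes\mathcal N\Lambda_\pm$. So Lemma \ref{reflect} applies to the
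corners cut out by $p$. Since $\Tor C_*(\sF E)$ is the average of the two numbers
$\Tor C_*(f_\pm^*E)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Det-acyclicity is contained in Corollary \ref{detclass}. Let $E_k=(\rho_k,h_k)$
be as in Lemma \ref{untwist}. Smoothing does not change the representation. So
Lemmas \ref{transfer} and \ref{monotone} give for every $k$
$$(-1)^n\frac{\Tor_{(2)}(M;\rho)}{\Vol(M)}\ge(-1)^n\frac{\Tor_{(2)}(X;\rho_k)}{\Vol(X)} .$$
By Corollary \ref{detclass}, $\Tor C_*(E_k)$ converges to the untwisted torsion
of $X$ per unit volume, which is $(-1)^n\alpha_d$ by \cite{HS}. By \eqref{delta}
the oscillation of the function $\tau(\log h_k)$ on $X$ tends to $0$. Since
$\chi(X)=0$, so does the correction term in \eqref{anomaly}. Thus the right side
converges to $\alpha_d$, and undoing the normalization $\tau(1)=1$ gives the
theorem.
\end{proof}

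Coefficients in von Neumann algebras occur naturally in fibre bundles. This yields
a bound for the ordinary, untwisted $L^2$-torsion of total spaces. We return to
unnormalized traces.

\begin{proposition}\label{bundles}
Let $F\to Y\to M$ be a smooth fibre bundle of closed connected manifolds, with $M$
hyperbolic of dimension $d=2n+1\ge3$ and $\dim F=2m$. Suppose that the universal
covering of $F$ is of determinant class and has no $L^2$-homology outside degree
$m$. Then the universal covering of $Y$ is det-acyclic and
$$(-1)^{n+m}\Tor_{(2)}(Y)\ge|\chi(F)|\,\alpha_d\Vol(M),$$
with equality for $Y=M\times F$. In particular, if $F$ is an orientable surface of
genus $g\ge2$, then for every monodromy
$$(-1)^{n+1}\Tor_{(2)}(Y)\ge(2g-2)\,\alpha_d\Vol(M)>0 .$$
\end{proposition}

\begin{proof}
As $M$ is aspherical, $\pi_1(F)$ is the kernel of $\Pi=\pi_1(Y)\to\Gamma$.
Triangulate $F$, trivialize the bundle over the cells of $M$, and make the
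attaching maps cellular. By the sum formula for Whitehead torsion, this gives a
CW-complex in the simple homotopy type of $Y$ whose cells are products. Its
$L^2$-chain complex is $C=\bigoplus C_{p,q}$, with $p$ the degree in $M$ and $q$
the degree in $F$. The boundary is $\partial^{(0)}+\partial^{(1)}+\cdots$, where
$\partial^{(r)}$ lowers $p$ by $r$ and $\partial^{(0)}$ is the boundary of $F$ up
to sign.

Let $C''\subset C'\subset C$ be the subcomplexes which consist of all $C_{p,q}$
with $q>m$ together with, for $q=m$, the closed image and the kernel of
$\partial^{(0)}$, respectively. Filter $C''$ and $C/C'$ by $p$. In each case the
quotients consist of one copy of a fixed det-acyclic complex for each cell of $M$,
shifted by the dimension of that cell. Since $\chi(M)=0$, both $C''$ and $C/C'$ are
det-acyclic with torsion $0$.

Up to a shift by $m$, the complex $C'/C''$ is the cellular complex of $M$ with
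local coefficients in the Hilbert $\Pi$-module $\cH$ induced from the $m$-th
$L^2$-homology of the universal covering of $F$. Its dimension is $|\chi(F)|$. If
this is $0$ we are done. Otherwise fibre transport defines a representation $\rho$
of $\Gamma$ in $\cA=\operatorname{End}_\Pi(\cH)$. Fibre transport is given by
diffeomorphisms, which are simple homotopy equivalences. The change of torsion
under such a map is the alternating sum of the $\logdet$ of the induced maps on
$L^2$-homology \cite[Theorem 3.35]{Lbook}, and here only degree $m$ contributes.
So these maps have determinant $1$, and $\rho$ is unimodular.

The module $\cH$ is an orthogonal sum indexed by $\Gamma$, and $\rho(\gamma)$
permutes the summands as $\gamma$ does. Hence a word in the $\rho(\gamma)$ and
$\rho(\gamma)^*$ has trace $0$ unless the corresponding word in the $\gamma$ and
$\gamma^{-1}$ is trivial. Replacing $\rho(\gamma)$ by
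$\rho(\gamma)\otimes\gamma\in\cA\bar\otimes\mathcal N\Gamma$ therefore changes no
spectral measure. It follows that
$$\Tor_{(2)}(Y)=(-1)^m\Tor_{(2)}(M;\rho),$$
and Theorem \ref{main} applies. For a product, $\rho$ is unitary.
\end{proof}

\end{document}
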